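\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Dislocation dynamics with vector slip]{Dislocation dynamics in crystals with vector slip,\\ through collisions and dissociations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Peierls--Nabarro system
$$\eps B v_t=-A(-\Delta)^{1/2}v-\frac1\eps\nabla W(v)-\nabla U(v)+\sigma(t,x)$$
on a one-dimensional periodic cell. The slip $v$ takes values in $\R^m$. Dislocations can therefore combine and dissociate as well as annihilate, and there is no comparison principle.

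For arbitrary initial data with energy $O(|\log\eps|)$, we prove that the solutions converge for all times, along subsequences, to a step function with a bounded number of jumps. The sum of the squares of the Burgers vectors does not increase, which is Frank's rule. For a generic potential $W$, the jumps move according to the Peach--Koehler law, with a drag determined by their cores. If the initial cores are stable, the whole family converges up to the first collision.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

In the Peierls--Nabarro model, a dislocation is a transition layer in the slip between two elastic half-crystals. In discrete dislocation dynamics, it is a point driven by the Peach--Koehler force. The second description has been derived from the first when the slip is a scalar. In a crystal, however, the slip is a vector in the glide plane and the misfit energy is a function of this vector, the $\gamma$-surface of \cite{Vit,Sch94}. This is what allows two dislocations to combine into a third, and one dislocation to split into partials, see \cite{HL}. Our purpose is to derive dislocation dynamics from the vector model, for general initial data and for all times.

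Let $\mathcal L\subset\R^m$ be a lattice of full rank, fix $\beta\in\mathcal L$, and set $\T:=\R/2\pi\Z$. The unknown $v=v_\eps:[0,+\infty)\times\R\to\R^m$ solves
\begin{equation}\label{PN}
\left\{\begin{array}{l}
\eps Bv_t=-A\Lambda v-\dfrac1\eps\nabla W(v)-\nabla U(v)+\sigma(t,x),\\[1ex]
v(t,x+2\pi)=v(t,x)+\beta .
\end{array}\right.
\end{equation}
Here $\Lambda v=(-\Delta)^{1/2}v=Hv_x$, where $H$ is the Hilbert transform. The elasticity matrix $A$ and the friction matrix $B$ are symmetric and positive definite. We assume that
\begin{equation}\label{Wass}
\left\{\begin{array}{l}
W,U\in C^\infty(\R^m)\text{ are $\mathcal L$-periodic},\\
W\ge0,\text{ and the set of wells }Z:=\{W=0\}\text{ is not empty},\\
D^2W(a)>0\text{ for every }a\in Z.
\end{array}\right.
\end{equation}
The set $Z$ may be larger than $\mathcal L$. This allows for partial dislocations, and $U$ is then the energy of the stacking fault between them. The applied stress $\sigma$ is smooth on $[0,+\infty)\times\T$, and $\sigma,\sigma_x,\sigma_t$ are bounded. For $m=1$, $A=\pi$, $B=1$ and $U=0$, \eqref{PN} is the periodic version of the rescaled equation of \cite{DFV}, at the order $s=1/2$ given by linear elasticity.

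The system is semilinear and its nonlinearity has bounded derivatives, so smooth data give unique global smooth solutions. Its energy is
$$E_\eps(v):=\frac12\int_\T A\Lambda v\cdot\Big(v-\frac{\beta x}{2\pi}\Big)\,dx+\frac1\eps\int_\T W(v)\,dx .$$
One dislocation has energy of order $|\log\eps|$. Apart from smoothness, we only require of the initial data that
\begin{equation}\label{data}
E_\eps(v_\eps(0))\le M|\log\eps|,\qquad \sup_\eps\Big|\int_0^{2\pi}v_\eps(0,x)\,dx\Big|<+\infty .
\end{equation}
The second condition can always be achieved by adding a vector of $\mathcal L$.

A \emph{step function} is a map $u:\R\to Z$ with $u(x+2\pi)=u(x)+\beta$ and finitely many jumps in a period. Its jump points $x_i\in\T$ are its \emph{dislocations}, and $b_i:=u(x_i+)-u(x_i-)$ are their \emph{Burgers vectors}. The \emph{Peach--Koehler force} on $x_i$, including the pull of the stacking faults, is
\begin{equation}\label{PK}
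\begin{split}
\mathcal F(t,x_i):={}&\frac1{2\pi}\sum_{j\ne i}b_i\cdot Ab_j\,\cot\frac{x_i-x_j}2-b_i\cdot\sigma(t,x_i)\\
&+U(u(x_i+))-U(u(x_i-)).
\end{split}
\end{equation}
The first result holds for every potential satisfying \eqref{Wass}.

\begin{theorem}\label{TH1}
Let $v_\eps$ solve \eqref{PN} and satisfy \eqref{data}. Every sequence $\eps\to0$ has a subsequence along which the following holds for all $T>0$.
\begin{enumerate}
\item[(i)] $v_\eps\to v_0$ in $C([0,T];L^1(0,2\pi))$. For every $t\ge0$, $v_0(t)$ is a step function with at most $CM$ dislocations, where $C=C(A,Z)$. For $t\le T$ and $0<h\le1/4$,
$$\|v_0(t+h)-v_0(t)\|_{L^1}\le C_T\sqrt{h\,|\log h|}.$$
\item[(ii)] $E_\eps(v_\eps(t))/|\log\eps|$ converges for every $t$ to a nonincreasing function $Q(t)$, and
$$Q(t)=\frac1{2\pi}\sum_i b_i(t)\cdot Ab_i(t)\quad\text{for a.e. }t,$$
where the sum runs over the dislocations of $v_0(t)$. The set $\mathcal T$ formed by $0$ and the discontinuities of $Q$ is finite. The dissipation $\eps\int_I\int_\T|\partial_tv_\eps|^2$ stays bounded for each compact interval $I$ disjoint from $\mathcal T$.
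\item[(iii)] For every $X\in C^\infty(\T)$,
$$-\int_\T\eps B\partial_tv_\eps\cdot\partial_xv_\eps\,X\,dx\longrightarrow\sum_i\mathcal F(t,x_i(t))\,X(x_i(t))\quad\text{in }L^1(0,T).$$
\end{enumerate}
\end{theorem}

The monotonicity in (ii) is Frank's rule for dislocation reactions. To turn the balance of forces (iii) into a law of motion, one has to look inside the cores.

A \emph{profile} is a smooth solution $\vp:\R\to\R^m$ of
\begin{equation}\label{prof}
A\Lambda\vp+\nabla W(\vp)=0,\qquad \vp'\in L^2(\R),\qquad W(\vp)\in L^1(\R),
\end{equation}
whose limits $\vp(\pm\infty)\in Z$ are distinct. Its Burgers vector and its \emph{drag} are
$$b(\vp):=\vp(+\infty)-\vp(-\infty),\qquad \mu(\vp):=\int_\R B\vp'\cdot\vp' .$$
A \emph{chain} is a list of profiles $\vp_1,\dots,\vp_k$ with $\vp_j(+\infty)=\vp_{j+1}(-\infty)$. A profile is \emph{nondegenerate} if the kernel of $L_\vp:=A\Lambda+D^2W(\vp)$ in $H^1(\R)$ is spanned by $\vp'$. It is \emph{stable} if, in addition, $L_\vp\ge0$. We use the condition
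\begin{equation}\label{count}
\text{there are at most countably many profiles, up to translation.}
\end{equation}

\begin{theorem}\label{TH2}
Assume \eqref{count} and let $v_0$ be as in Theorem~\ref{TH1}. There is a closed countable set $\mathcal R\subset[0,+\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] Each $t_0\notin\mathcal R$ has a neighborhood $I$ on which
$$\partial_xv_0(t)=\sum_{j=1}^Nb(\vp_j)\,\delta_{x_j(t)},$$
for a fixed chain $\vp_1,\dots,\vp_N$ and curves $x_1\le\dots\le x_N\le x_1+2\pi$ in $H^1(I)$.
\item[(ii)] For a.e.\ $t$ and every dislocation $x$ of $v_0(t)$, with Burgers vector $b$, the curves through $(t,x)$ have a common velocity $\dot x$, and
\begin{equation}\label{law}
\big(\mu(\psi_1)+\dots+\mu(\psi_k)\big)\,\dot x=\mathcal F(t,x).
\end{equation}
Here $\psi_1,\dots,\psi_k$ is a chain from $v_0(t,x-)$ to $v_0(t,x+)$ such that
\begin{equation}\label{bal}
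\sum_{i=1}^k b(\psi_i)\cdot Ab(\psi_i)=b\cdot Ab .
\end{equation}
\item[(iii)] If the profiles in {\rm(i)} are nondegenerate and the points $x_j(t_0)$ are distinct in $\T$, then near $t_0$ the curves are smooth and
\begin{equation}\label{ODE}
\mu(\vp_j)\,\dot x_j=\mathcal F(t,x_j),\qquad j=1,\dots,N.
\end{equation}
\end{enumerate}
\end{theorem}

The chain in \eqref{law} is obtained by blowing up $v_\eps(t)$ near $x$. By \eqref{bal}, it is a single profile whenever $b\cdot Ab$ is less than twice its smallest possible value. Longer chains are groups of dislocations with no net logarithmic interaction, such as two with $A$-orthogonal Burgers vectors.

Condition \eqref{count} can fail, for instance when the system decouples. It holds generically, in the following sense.

\begin{theorem}\label{TH3}
Let $m\ge2$ and let $W$ satisfy \eqref{Wass}. There are smooth periodic functions $Y_1,Y_2,\dots$ such that, for $\theta$ in the open unit ball of $\ell^2$, the potential $W_\theta:=W+\sum_k\theta_kY_k$ satisfies \eqref{Wass}, has the same wells as $W$, and tends to $W$ in $C^\infty$ as $\theta\to0$. For all $\theta$ outside a meagre set, every profile of $W_\theta$ is nondegenerate and \eqref{count} holds.
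\end{theorem}

An unstable core may dissociate or change its shape, and for this reason the limit is taken along subsequences. Stable cores persist until they collide. To state this, let $\vp_1,\dots,\vp_N$ be a chain with $\sum_j b(\vp_j)=\beta$, and let $x_1^0<\dots<x_N^0<x_1^0+2\pi$. Let $u^0$ be the step function that jumps from $\vp_j(-\infty)$ to $\vp_j(+\infty)$ at $x_j^0$. Set $\bar\vp_j(\xi):=\vp_j(\pm\infty)$ for $\pm\xi>0$, and
\begin{equation}\label{glued}
v_\eps(0,x):=u^0(x)+\sum_{j=1}^N\chi(x-x_j^0)\,(\vp_j-\bar\vp_j)\Big(\frac{x-x_j^0}\eps\Big).
\end{equation}
Here $\chi$ is a cutoff with small support, equal to $1$ near $0$, and the sum is extended periodically.

\begin{theorem}\label{TH4}
Assume \eqref{count}, and take the data \eqref{glued} with stable profiles $\vp_j$. Let $(x_j(t))$ solve \eqref{ODE} with $x_j(0)=x_j^0$, up to its first collision time $T_*\le+\infty$. Then, for every $T<T_*$, the whole family $v_\eps$ converges in $C([0,T];L^1(0,2\pi))$ to the step function that jumps from $\vp_j(-\infty)$ to $\vp_j(+\infty)$ at $x_j(t)$.
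\end{theorem}

For scalar slip on the line, the limit was found by Gonz\'alez and Monneau \cite{GM}. Their theorem was extended to $(-\Delta)^s$ by Dipierro, Palatucci and Valdinoci \cite{DPV} for $s>1/2$, and by Dipierro, Figalli and Valdinoci \cite{DFV} for $s<1/2$. Opposite orientations and collisions were studied by Patrizi and Valdinoci \cite{PV15,PV16}, and van Meurs and Patrizi \cite{vMP} proved convergence through all annihilations for $s=1/2$. Curved scalar fronts are treated in \cite{PVa,HP}. These works start from superpositions of layers and use sub- and supersolutions.

For vector slip, the static line-tension limit is due to Conti, Garroni and M\"uller \cite{CGM}. We know of no earlier derivation of the dynamics, even for prepared data before the first collision. Local gradient systems, in which fronts move exponentially slowly, are studied in \cite{BOS11,Fus}.

The closest analogues of Theorems~\ref{TH1} and~\ref{TH2} are the results of Bethuel, Orlandi and Smets \cite{BOS05,BOS07} and of Serfaty \cite{Ser} on colliding and splitting Ginzburg--Landau vortices. We follow their plan of studying each time slice as an almost stationary state. In particular, the idea of bounding the excess energy by the logarithm of the dissipation comes from \cite{Ser}. One difference is that the drag of a vortex is determined by its degree, whereas the drag of a dislocation depends on the shape of its core, which the leading term of the energy does not detect.

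The estimate on which everything rests is stationary. Let $\mathcal Q$ be the set of finite sums $\frac1{2\pi}\sum_jb_j\cdot Ab_j$ with $b_j\in Z-Z$. It contains $0$ and is locally finite.

\begin{theorem}\label{TH5}
For every $M$ there are $C,\eps_0>0$ with the following property. Let $\eps\le\eps_0$, $t\ge0$, and let $v$ be smooth, with $v(x+2\pi)=v(x)+\beta$ and $E_\eps(v)\le M|\log\eps|$. Set
\begin{equation}\label{defK}
f:=A\Lambda v+\frac1\eps\nabla W(v)+\nabla U(v)-\sigma(t,\cdot),\qquad K:=2+\eps^{-1/2}\|f\|_{L^2(\T)}.
\end{equation}
Then
$$\dist\big(E_\eps(v),\,|\log\eps|\,\mathcal Q\big)\le C\log K .$$
If $K\le\eps^{-1/4}$, then also $\eps^{-1}\int_\T W(v)\le C$.
\end{theorem}

The proof uses the Hopf differential of the harmonic extension of $v$, so it is specific to the half-Laplacian. We do not treat other fractional orders, and we do not claim that the outcome of a reaction is unique.

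Generic nondegeneracy of heteroclinics of ordinary differential equations is studied in \cite{Sch02,JR}. The additional difficulty in Theorem~\ref{TH3} is that a solution of a nonlocal equation may retrace its own path, so that the effects of a perturbation of $W$ may cancel. We exclude this by means of the logarithmic singularity of the Green function.

Section~\ref{S:id} fixes the notation and proves two identities. Sections~\ref{S:count} and~\ref{S:split} bound the number of cores, describe them, and prove Theorem~\ref{TH5}. Theorem~\ref{TH1} follows in Section~\ref{S:1}. In Section~\ref{S:track} we follow the cores in time, which leads to Theorems~\ref{TH2} and~\ref{TH4} in Sections~\ref{S:2} and~\ref{S:4}. Section~\ref{S:3} proves Theorem~\ref{TH3}.

\section{Notation and two identities}\label{S:id}

The substitution $v\mapsto A^{1/2}v$ preserves the form of the problem. From now on we assume that $A$ is the identity. We write $\ell:=|\log\eps|$, $c_0:=\beta/2\pi$, and $[u]^2:=\int\Lambda u\cdot u$ for periodic or decaying $u$. Constants may depend on $W,U,B,\sigma,\beta$.

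Fix $\delta_0,c_1>0$ such that the closed balls $\overline B_{2\delta_0}(a)$, $a\in Z$, are disjoint and $D^2W\ge c_1$ on them. Let $\rho:\R^m\to\R^m$ be smooth and periodic, with $\rho(p)=p-a$ on $B_{\delta_0}(a)$, and let $\Pi(p):=p-\rho(p)$. The function $W$ is comparable to $\dist(\cdot,Z)^2$, and
\begin{equation}\label{rho}
|\rho|^2+|\nabla W|^2+|D\Pi|^2\le CW .
\end{equation}

A \emph{state} is a smooth function $v$ with $v(x+2\pi)=v(x)+\beta$, together with values of $\eps\in(0,1/2)$ and $t$. To a state we associate $E:=E_\eps(v)$, the quantities $f$ and $K$ of \eqref{defK}, and
$$w:=\frac{W(v)}\eps,\qquad P:=\int_\T w,\qquad S:=\{x\in\T:\dist(v(x),Z)\ge\delta_0\}.$$
At the scale of the cores we use $V(\xi):=v(\eps\xi)$, the circle $\T_\eps:=\R/(2\pi/\eps)\Z$ and the set $S':=S/\eps$. Then $P=\int_{\T_\eps}W(V)$ and
\begin{equation}\label{micro}
\Lambda V+\nabla W(V)=G,\qquad \big|\,\|G\|_{L^2(\T_\eps)}-\eps K\big|\le C\sqrt\eps .
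\end{equation}
Applying $H$, we obtain
\begin{equation}\label{Vprime}
V'=\eps c_0+H\big(\nabla W(V)-G\big).
\end{equation}
The norms of $H$ on $L^2(\T_\eps)$ and $L^4(\T_\eps)$ do not depend on $\eps$. Hence
\begin{equation}\label{H1}
\eps\|v_x\|_{L^2(\T)}^2=\|V'\|^2_{L^2(\T_\eps)}\le C(1+P+\eps^2K^2).
\end{equation}
By \eqref{rho} and the Cauchy--Schwarz inequality, and since $\rho$ is bounded,
\begin{equation}\label{BV}
\|\partial_x\Pi(v)\|_{L^1(\T)}+\operatorname*{osc}_{[0,2\pi]}v\le C(1+P)\qquad\text{if }\eps K\le1 .
\end{equation}

The first identity is the balance of forces, symmetrized as in the weak vorticity formulation of the Euler equations \cite{Scho}.

\begin{lemma}\label{L:stress}
For every state and every $X\in C^\infty(\T)$,
\begin{equation}\label{stress}
\int_\T f\cdot v_x\,X=\mathcal B_X(v)-\int_\T wX'-\int_\T U(v)X'-\int_\T\sigma\cdot v_x\,X,
\end{equation}
where
$$\mathcal B_X(v):=\frac1{4\pi}\iint_{\T^2}\big(X(x)-X(y)\big)\cot\frac{x-y}2\;v_x(x)\cdot v_x(y)\,dx\,dy .$$
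The functional $\mathcal B_X$ extends continuously to $v\in L^1(0,2\pi)$.
\end{lemma}

\begin{proof}
Multiply \eqref{defK} by $v_xX$ and integrate by parts in the terms containing $W$ and $U$. The kernel $\frac1{2\pi}\cot\frac{x-y}2$ of $H$ is odd, so $\int\Lambda v\cdot v_xX=\mathcal B_X(v)$. The kernel of $\mathcal B_X$ is smooth on $\T^2$, which gives the continuity.
\end{proof}

The second identity is a complex form of the Hamiltonian identity of Cabr\'e and Sol\`a-Morales \cite{CSM}, with an error term. Let $\kappa(z):=\frac i{2\pi}\cot\frac z2$. If $g$ is real with Fourier coefficients $\hat g_k$ and $\operatorname{Im}z>0$, then
$$(\kappa*g)(z):=\int_\T\kappa(z-x)g(x)\,dx=\hat g_0+2\sum_{k>0}\hat g_ke^{ikz}.$$
This function is holomorphic, with boundary values $g+iHg$. We set $F:=\kappa*v_x$ and extend the dot product bilinearly to $\mathbb C^m$.

\begin{lemma}\label{L:Hopf}
If $\eps K\le1$ and $0<y=\operatorname{Im}z\le1$, then
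\begin{equation}\label{Hopf}
\big|F(z)\cdot F(z)+2i\,(\kappa'*w)(z)\big|\le\frac{CK(1+P)}y .
\end{equation}
\end{lemma}

\begin{proof}
Let $r:=f+\sigma-\nabla U(v)$. The holomorphic function $F\cdot F$ tends to $|c_0|^2$ as $y\to+\infty$. Its imaginary part on the boundary is $2v_x\cdot\Lambda v=2r\cdot v_x-2w_x$. Therefore
$$F\cdot F+2i\,\kappa'*w=|c_0|^2+2i\,\kappa*(r\cdot v_x).$$
For any smooth periodic $X$ we have
$$\Big|\int_\T r\cdot v_x\,X\Big|\le CK(1+P)\big(\|X\|_{L^\infty}+\|X'\|_{L^1}\big).$$
Indeed, for the term containing $f$ this follows from \eqref{H1}. For the other two we integrate by parts and use \eqref{BV} and the boundedness of $U$. Both norms are at most $C/y$ when $X=\kappa(z-\cdot)$.
\end{proof}

We also record the usual consequence of nondegeneracy.

\begin{lemma}\label{L:isol}
For every profile $\vp$, the operator $L_\vp:H^1(\R)\to L^2(\R)$ is Fredholm of index zero and its range is $(\ker L_\vp)^\perp$. If $\vp$ is nondegenerate, every profile $\psi$ with $\|\psi-\vp\|_{H^1}$ small is a translate of $\vp$. If all profiles are nondegenerate, then \eqref{count} holds.
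\end{lemma}

\begin{proof}
Since $D^2W(\vp)\ge c_1$ outside a compact set, the symmetric operator $L_\vp$ is a compact perturbation of an invertible one. If $\vp$ is nondegenerate, the map $(\psi,c)\mapsto\Lambda\psi+\nabla W(\psi)+c\psi'$ from $(\vp+H^1)\times\R$ to $L^2$ has at $(\vp,0)$ a surjective differential with one-dimensional kernel. Its zero set is locally a curve, which must consist of the translates of $\vp$. Finally, two profiles with the same limits differ by an element of $H^1$, and $H^1$ is separable.
\end{proof}

\section{Counting the cores}\label{S:count}

The energy bound alone allows about $|\log\eps|$ cores, arranged in narrow dipoles. We show that an almost stationary state has only a bounded number of them.

\begin{prop}\label{P:count}
If $E\le M\ell$ and $K\le\eps^{-1/4}$, then $P\le C(M)$.
\end{prop}

\begin{proof}
We will bound $P$ by a multiple of its own logarithm. Let $P_S:=\int_Sw$, so that $|S'|\le CP_S$.

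\emph{Step 1: $P\le C(1+P_S)$.} Test \eqref{micro} with $\rho(V)$. We have
$$\int\nabla W(V)\cdot\rho(V)\ge cP-CP_S,\qquad \Lambda V=\Lambda\rho(V)+H\big(\Pi(V)'\big).$$
The function $\Pi(V)'$ vanishes outside $S'$, and $[\rho(V)]^2\ge0$. Thus
$$cP\le CP_S+C\sqrt P\,\big(\|G\|_{L^2}+\|V'\|_{L^2(S')}\big).$$
By \eqref{Vprime}, the $L^4$ bound for $H$ and the inequality $|\nabla W|^4\le CW$,
$$\|V'\|_{L^2(S')}\le C+C|S'|^{1/4}\|\nabla W(V)\|_{L^4}\le C+CP_S^{1/4}P^{1/4}.$$
The claim follows from Young's inequality.

\emph{Step 2: a covering of $S$.} By \eqref{H1}, $|V(\xi)-V(\xi')|^2\le C(1+P)|\xi-\xi'|$ for $|\xi-\xi'|\le1$. So each point of $S'$ is the center of an interval of length $c/(1+P)$ on which $W(V)\ge c$. Taking a maximal $1$-separated subset of $S'$, we find that
\begin{equation}\label{cover}
\begin{array}{c}
S\text{ is covered by at most }J:=C(1+P)^2\text{ intervals}\\
\text{of radius $\eps$ with centers in }S.
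\end{array}
\end{equation}
This step only uses $\eps K\le1$. For $y\ge\eps$, the $y$-neighborhood $S_y$ of $S$ has measure at most $4Jy$.

\emph{Step 3: $P_S\le C(M)(1+\log J)$.} Let $\tilde w(x,y):=\operatorname{Re}(\kappa*w)(x+iy)$ be the Poisson integral of $w$. The Poisson kernel at height $y$ gives mass at least $1/2$ to $(-y,y)$, so
$$P_S\le2\int_{S_y}\tilde w(x,y)\,dx .$$
We have $\partial_y\tilde w=\operatorname{Re}(i\kappa'*w)$ and $\tilde w(x,1)\le CP$. Hence \eqref{Hopf} gives, for $\eps\le y\le1$,
$$\tilde w(x,y)\le\frac12\int_y^1|F(x+i\eta)|^2\,d\eta+CK(1+P)\ell .$$
Let $e(\eta):=\int_\T|F(x+i\eta)|^2dx$. By Parseval's identity, $e$ is nonincreasing and $\int_0^1e\le2E+C$. Since $F(\cdot+i\eta)$ is the Poisson integral of $F(\cdot+i\eta/2)$, we also have $|F(x+i\eta)|^2\le C\eta^{-1}e(\eta/2)$ for $\eta\le1$. Consequently
$$P_S\le C\int_y^1\min\Big\{1,\frac{Jy}\eta\Big\}\,e(\eta/2)\,d\eta+CJyK(1+P)\ell .$$
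For $y\le\sqrt\eps$ the last term is at most $C(M)\eps^{1/4}\ell^4$, because $P\le M\ell$. We integrate over $y\in(\eps,\sqrt\eps)$ with respect to $dy/y$, and use
$$\int_0^\eta\min\Big\{1,\frac{Jy}\eta\Big\}\frac{dy}y=1+\log J .$$
The result is $\ell P_S\le C(1+\log J)(E+1)+C(M)\ell$, as claimed.

The three steps give $P\le C(M)\big(1+\log(1+P)\big)$, and so $P\le C(M)$.
\end{proof}

\section{Splitting into profiles and proof of Theorem~\ref{TH5}}\label{S:split}

Let $\vp_1,\dots,\vp_N$ be a chain with $\sum_jb(\vp_j)=\beta$, and let $x_1<\dots<x_N<x_1+2\pi$. We write
$$b_j:=b(\vp_j),\qquad \mu_j:=\mu(\vp_j),\qquad q_j:=\int_\R W(\vp_j),\qquad \xi_j:=x_j/\eps,$$
with $\xi_{j+N}:=\xi_j+2\pi/\eps$. The distance between $x_j$ and $x_l$ in $\T$ is $d_{jl}$. Let $C_j$ be the interval between $(\xi_{j-1}+\xi_j)/2$ and $(\xi_j+\xi_{j+1})/2$. For a state $v$ we set
$$\Delta(v;\vp,x):=\sum_{j=1}^N\Big(\|V-\vp_j(\cdot-\xi_j)\|_{H^1(C_j)}+\frac1{\xi_{j+1}-\xi_j}\Big).$$
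A sequence of states $v_n$ with $\eps_n\to0$ \emph{splits into $\vp_1,\dots,\vp_N$ at the points $x_j^n$} if $\Delta(v_n;\vp,x^n)\to0$. When $\beta=0$ we allow $N=0$, with $\Delta:=\min_{a\in Z}\|V-a\|_{H^1(\T_\eps)}$. We usually omit the index $n$.

If $\Delta\le1$ and $\bar v$ is the step function that jumps from $\vp_j(-\infty)$ to $\vp_j(+\infty)$ at $x_j$, then
\begin{equation}\label{step}
\|v-\bar v\|_{L^2(\T)}^2\le C\eps,
\end{equation}
where $C$ depends on the chain. Indeed, $\vp_j-\bar\vp_j\in L^2(\R)$.

For $u\in L^2(\R)$, let $u^{[j]}\in L^2(\T_\eps)$ be equal to $u(\cdot-\xi_j)$ on $C_j$ and to $0$ on the other cells. If all the gaps $\xi_{j+1}-\xi_j$ tend to infinity, then
\begin{equation}\label{transp}
H(u^{[j]})-(Hu)^{[j]}\to0\quad\text{in }L^2(\T_\eps).
\end{equation}
By density, it suffices to check this for $u\in C_c^\infty$. In that case it holds because the periodic Hilbert kernel differs from $1/(\pi\xi)$ by $O(\eps)$ on a period.

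\begin{lemma}\label{L:prop}
Suppose that $v_n$ splits into $\vp_1,\dots,\vp_N$. Then:
\begin{enumerate}
\item[(a)] $\eps K\to0$ and $P\to Q:=\sum_jq_j$.
\item[(b)] Let $y_n/\eps_n\to+\infty$ and $y_nK_n\to0$. Let $\mathcal J$ be a set of indices such that, for $j\in\mathcal J$, the ratio $d_{jl}/y$ tends to $0$ if $l\in\mathcal J$ and to $+\infty$ otherwise. Then
$$\Big|\sum_{j\in\mathcal J}b_j\Big|^2=2\pi\sum_{j\in\mathcal J}q_j .$$
In particular $|b_j|^2=2\pi q_j$ for each $j$, and $Q\in\mathcal Q$.
\item[(c)] $E=Q\ell+O(\log K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The functions $V'-\sum_j(\vp_j')^{[j]}$ and $\nabla W(V)-\sum_j(\nabla W(\vp_j))^{[j]}$ tend to $0$ in $L^2$. By \eqref{transp} and \eqref{prof}, so does $G$, and \eqref{micro} gives $\eps K\to0$. Similarly, $W(V)-\sum_jW(\vp_j)^{[j]}\to0$ in $L^1$.

(b) Fix $j\in\mathcal J$ and let $z:=x_j+iy$. By \eqref{step},
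$$y\,\Big|F(z)-\sum_lb_l\,\kappa(z-x_l)\Big|\le y\,\|\kappa'(z-\cdot)\|_{L^2}\|v-\bar v\|_{L^2}\le C\sqrt{\eps/y}\to0 .$$
Since $\kappa(z)=i/(\pi z)+O(|z|)$ near $0$, it follows that $yF(z)\to\frac1\pi\sum_{l\in\mathcal J}b_l$. The $L^1$ convergence in (a) gives $2iy^2(\kappa'*w)(z)\to-\frac2\pi\sum_{l\in\mathcal J}q_l$. We conclude by multiplying \eqref{Hopf} by $y^2$. The choice $\mathcal J=\{j\}$ is admissible if $y/\eps\to+\infty$ slowly enough.

(c) Let $c_k$ and $\bar c_k=\frac1{2\pi}\sum_jb_je^{-ikx_j}$ be the Fourier coefficients of $v_x$ and $\bar v_x$. Then $E=P+2\pi\sum_{k>0}|c_k|^2/k$. By \eqref{H1}, inserting the factor $e^{-2k\eps}$ changes this sum by $O(1)$. By \eqref{step}, $c_k=\bar c_k+ka_k$ with $\sum|a_k|^2\le C\eps$, and so
$$\sum_{k>0}\big||c_k|^2-|\bar c_k|^2\big|\frac{e^{-2k\eps}}k\le\sum_{k>0}\big(C|a_k|+k|a_k|^2\big)e^{-2k\eps}\le C .$$
Summing the series with coefficients $\bar c_k$, we get
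$$E=-\frac1{2\pi}\sum_{j,l}b_j\cdot b_l\log\big|1-e^{-2\eps+i(x_j-x_l)}\big|+O(1)=\int_\eps^\pi\Gamma(y)\frac{dy}y+O(1),$$
where $\Gamma(y):=\frac1{2\pi}\sum_{d_{jl}\le y}b_j\cdot b_l$, the terms $j=l$ being included.

We claim that there is $R$ such that, for large $n$, $\Gamma(y)=Q$ whenever $R\eps\le y\le1/(RK)$ and no $d_{jl}$ lies in $[y/R,Ry]$. Otherwise, along a subsequence, we find $y_n$ with $\Gamma(y_n)\ne Q$, $y_n/\eps_n\to+\infty$ and $y_nK_n\to0$, such that each ratio $d_{jl}/y_n$ tends to $0$ or to $+\infty$. The indices then fall into groups as in (b). Summing (b) over the groups gives $\Gamma(y_n)=Q$ for large $n$, a contradiction.

The values of $y\in(\eps,\pi)$ not covered by the claim have measure at most $C+\log K$ for $dy/y$, and $\Gamma$ is bounded. This proves (c).
\end{proof}

\begin{lemma}\label{L:comp}
Let $v_n$ be states with $\eps\to0$, $\eps K\to0$ and $P$ bounded. After adding vectors of $\mathcal L$ to the $v_n$, a subsequence splits. No addition is needed if the means of the $v_n$ are bounded.
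\end{lemma}

\begin{proof}
By \eqref{BV} we may assume that $v_n$ is locally bounded. By \eqref{cover}, $S'$ is covered by a bounded number of intervals of radius $1$ centered in $S'$. We pass to a subsequence and merge the centers that stay at bounded distance. This gives points $\xi_1<\dots<\xi_N$ of $S'\cap[0,2\pi/\eps)$ with diverging gaps, and a number $R_0$ such that $S'\subset\bigcup_jB_{R_0}(\xi_j)$.

By \eqref{H1}, we may assume that $V(\xi_j+\cdot)\to\vp_j$ locally uniformly, with $\vp_j'\in L^2$ and $0<\int W(\vp_j)<+\infty$. Between two consecutive balls $B_{R_0}(\xi_j)$, the function $V$ stays within $\delta_0$ of a single well. Hence the $\vp_j$ have limits in $Z$ that match as in a chain, with total jump $\beta$.

Next we show that no potential energy is lost between the cores, by a cutoff argument like that of \cite[Proposition 5.1]{DFV}. For $R\ge2R_0$, let $0\le\chi\le1$ vanish on $\bigcup_jB_R(\xi_j)$ and equal $1$ outside $\bigcup_jB_{2R}(\xi_j)$, with $|\chi'|\le C/R$. Write $\rho$ for $\rho(V)$. The kernel $k$ of $\Lambda$ on $\T_\eps$ satisfies $0\le k(\xi)\le C|\xi|^{-2}$ for $|\xi|\le\pi/\eps$. Thus
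$$\int\Lambda\rho\cdot\chi^2\rho=[\chi\rho]^2-\frac12\iint\rho(\xi)\cdot\rho(\xi')\,\big(\chi(\xi)-\chi(\xi')\big)^2k(\xi-\xi')\ge-\frac CR\|\rho\|_{L^2}^2 .$$
The function $\Pi(V)'$ is supported in $S'$ and bounded in $L^1$. Hence $|H(\Pi(V)')|\le C/\dist(\cdot,S')$, and $\|\chi H(\Pi(V)')\|_{L^2}\le CR^{-1/2}$. Testing \eqref{micro} with $\chi^2\rho$, we obtain
$$c_1\int\chi^2|\rho|^2\le C\big(\|G\|_{L^2}+R^{-1/2}\big).$$
Letting $n\to\infty$ and then $R\to\infty$, we see that $\|V-\vp_j(\cdot-\xi_j)\|_{L^2(C_j)}\to0$.

By \eqref{Vprime} and \eqref{transp}, it follows that $V'-\sum_j\big(H\nabla W(\vp_j)\big)^{[j]}\to0$ in $L^2$. Therefore $\vp_j'=H\nabla W(\vp_j)$ and $\Delta\to0$. In particular $\vp_j$ solves \eqref{prof}, and it is smooth by iteration of this formula.

It remains to see that $b_j\ne0$. The proof of Lemma~\ref{L:prop}(a),(b) did not use this fact, and it gives $|b_j|^2=2\pi q_j>0$.
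\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH5}]
The last statement is Proposition~\ref{P:count}. If $K>\eps^{-1/4}$, the first statement follows from $0\in\mathcal Q$ and $E\le4M\log K$. If it failed for $K\le\eps^{-1/4}$, there would be such states with $\eps\to0$ and $\dist(E,\ell\mathcal Q)/\log K\to+\infty$. By Proposition~\ref{P:count} and Lemma~\ref{L:comp} a subsequence would split, contradicting Lemma~\ref{L:prop}(c).
\end{proof}

\section{Proof of Theorem~\ref{TH1}}\label{S:1}

For a solution of \eqref{PN} we have $f=-\eps Bv_t$. Thus $K(t)^2$ is comparable to $1+D(t)$, where
$$D(t):=\eps\int_\T Bv_t\cdot v_t .$$
We work on $[0,T]$ with $\eps$ small, and constants may depend on $M$ and $T$. A diagonal argument then covers all $T$.

\emph{Step 1: the distribution of the dissipation.} By \eqref{rho},
\begin{equation}\label{Pit}
\|\partial_t\Pi(v)\|_{L^1}\le C\sqrt{PD}.
\end{equation}
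The quantity $\mathcal E:=E+\int U(v)-\int\sigma\cdot\rho(v)$ differs from $E$ by $O(1)$, and
$$\mathcal E'=-D+\int\sigma\cdot\partial_t\Pi(v)-\int\sigma_t\cdot\rho(v)\le-\frac D2+C(1+P).$$
Since $P\le E$, Gronwall's lemma gives $E\le C\ell$ on $[0,T]$. By Theorem~\ref{TH5}, $P\le C$ at the times when $K\le\eps^{-1/4}$, which we call \emph{good}. At the other times $P\le C\ell=o(K^2)$. Hence, for a suitable constant $C_*$, the function $\tilde{\mathcal E}(t):=\mathcal E(t)-C_*t$ satisfies
\begin{equation}\label{lyap}
\tilde{\mathcal E}'\le-cK^2,\qquad|\tilde{\mathcal E}|\le C\ell,\qquad\dist(\tilde{\mathcal E},\ell\mathcal Q)\le C\log K .
\end{equation}
Only a bounded number of points of $\mathcal Q$ are involved. For $R\ge2$, the monotone function $\tilde{\mathcal E}$ therefore maps $\{K\le R\}$ into a set of measure at most $C\log R$. It follows that $\int_{\{K\le R\}}K^2\,dt\le C\log R$. Summing over dyadic values of $K$, we obtain
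\begin{equation}\label{tail}
\int_{\{K>R\}}K\,dt\le\frac{C\log R}R,\qquad|\{K>R\}|\le\frac{C\log R}{R^2}.
\end{equation}
So the functions $K$ are equi-integrable on $[0,T]$, although $\int K^2$ may be of order $\ell$. By Fatou's lemma, along any subsequence,
\begin{equation}\label{fatou}
\liminf K(t)<+\infty\quad\text{for a.e. }t .
\end{equation}

\emph{Step 2: compactness.} By \eqref{Pit} and \eqref{tail}, the times that are not good contribute at most $C\ell^{3/2}\eps^{1/4}$ to $\int\|\partial_t\Pi(v)\|_{L^1}\,dt$. Thus
$$\|\Pi(v(t+h))-\Pi(v(t))\|_{L^1}\le C\Big(Rh+\frac{\log R}R\Big)+o(1).$$
For $R=(|\log h|/h)^{1/2}$, this is at most $C\sqrt{h|\log h|}+o(1)$. In particular the means of $v(t)$ are bounded.

By \eqref{BV}, $\Pi(v(t))$ is bounded in $BV(0,2\pi)$ at good times, and every time is within $o(1)$ of a good one. Also $\|\rho(v)\|_{L^2}^2\le C\int W(v)\le C\eps\ell$. By the Arzel\`a--Ascoli argument, a subsequence converges in $C([0,T];L^1)$ to a function $v_0$ with the stated modulus of continuity. Each $v_0(t)$ is in $BV$ and takes values in $Z$, so it is a step function.

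\emph{Step 3: the times at which $K$ is bounded.} Fix $t$, and consider a subsequence along which $K(t)$ is bounded. A further subsequence splits, by Lemma~\ref{L:comp}, and we may assume that the points $x_j^n$ converge. We group the indices according to the limit of $x_j^n$ in $\T$, and apply Lemma~\ref{L:prop}(b) with $y_n\to0$ slowly. Each group $\mathcal J$ satisfies
\begin{equation}\label{group}
\Big|\sum_{j\in\mathcal J}b(\vp_j)\Big|^2=\sum_{j\in\mathcal J}|b(\vp_j)|^2>0 .
\end{equation}
By \eqref{step}, the groups correspond exactly to the dislocations $x_i(t)$ of $v_0(t)$, and $\sum_{j\in\mathcal J}b(\vp_j)=b_i(t)$. Lemma~\ref{L:prop} now gives
\begin{equation}\label{slice}
w\,dx\rightharpoonup\frac1{2\pi}\sum_i|b_i(t)|^2\delta_{x_i(t)},\qquad\frac E\ell\to\frac1{2\pi}\sum_i|b_i(t)|^2 .
\end{equation}
These limits depend only on $v_0(t)$. So \eqref{slice} holds along every subsequence on which $K(t)$ is bounded.

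\emph{Step 4: proof of {\rm(i)} and {\rm(ii)}.} By Helly's theorem we may assume that $\tilde{\mathcal E}/\ell$, and hence $E/\ell$, converges at every $t$ to a nonincreasing function $Q\le M$. The formula for $Q$ follows from \eqref{fatou} and \eqref{slice}. Thus $Q(t)$ lies for a.e.\ $t$ in the finite set $\mathcal Q\cap[0,M]$, and $\mathcal T$ is finite. Since nonzero elements of $Z-Z$ have length bounded below, the total variation of $v_0(t)$ is at most $CM$ for a.e.\ $t$. By lower semicontinuity this holds for all $t$, which bounds the number of dislocations.

Let $[t_1,t_2]$ be disjoint from $\mathcal T$, and choose $\tau>0$ so that $Q$ is constant on $[t_1-\tau,t_2+\tau]$. By \eqref{tail}, there are $R$ and times $t_1^\eps\in(t_1-\tau,t_1)$, $t_2^\eps\in(t_2,t_2+\tau)$ at which $K\le R$. By monotonicity, $\tilde{\mathcal E}(t_i^\eps)/\ell\to Q$. Since $\mathcal Q$ is discrete, \eqref{lyap} improves this to $\tilde{\mathcal E}(t_i^\eps)=Q\ell+O(\log R)$. Hence $\int_{t_1}^{t_2}K^2\le C\log R$.

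\emph{Step 5: proof of {\rm(iii)}.} We first claim that
$$\int_\T wX'\to\frac1{2\pi}\sum_i|b_i|^2X'(x_i)\quad\text{in }L^1(0,T).$$
The difference of the two sides, multiplied by the indicator function of $\{K\le R\}$, is bounded and tends to $0$ for every $t$, by Step 3. Its $L^1$ norm on $\{K>R\}$ is at most $CR^{-2}\log R+C\ell^2\sqrt\eps$, by \eqref{tail}. This proves the claim.

The other terms on the right of \eqref{stress} converge uniformly in $t$, by Step 2. For a step function,
$$\mathcal B_X(v_0)=\frac1{2\pi}\sum_i|b_i|^2X'(x_i)+\frac1{2\pi}\sum_iX(x_i)\sum_{j\ne i}b_i\cdot b_j\cot\frac{x_i-x_j}2 .$$
The first sum cancels the limit of $\int wX'$, and the remaining terms add up to $\sum_i\mathcal F(t,x_i)X(x_i)$. \qed

\section{Following the cores in time}\label{S:track}

For a solution of \eqref{PN}, let $g:=\eps V_t$. Then, with norms and scalar products in $L^2(\T_\eps)$,
\begin{equation}\label{g}
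K=2+\|Bg\|,\qquad D=\langle Bg,g\rangle,\qquad\int_\T\eps Bv_t\cdot v_x\,X=\langle g,BV'\,X(\eps\,\cdot)\rangle .
\end{equation}
Differentiating \eqref{PN} in time and testing with $v_t$, we find
\begin{equation}\label{Dprime}
\frac{\eps^2}2D'=-[g]^2-\langle D^2W(V)g,g\rangle+O(\eps K^2).
\end{equation}
In particular $(\eps^2D)'\le CK^2$. Thus $\eps K$ stays small as long as little energy is dissipated. The next lemma shows that the cores keep their shape during such a period.

\begin{lemma}\label{L:track}
Assume \eqref{count}. Let $v_n$ solve \eqref{PN} with $\eps_n\to0$. Let $I_n$ be compact time intervals with $\sup_{I_n}\eps K\to0$. Suppose that, for some $t_n\in I_n$, the sequence $v_n(t_n)$ splits into $\vp_1,\dots,\vp_N$ at points $\hat x_j^n$. Then, for large $n$, there are curves $x_j^n\in C^1(I_n)$ with $|x_j^n(t_n)-\hat x_j^n|\le\eps_n$ and numbers $\eta_n\to0$ such that, on $I_n$,
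\begin{equation}\label{chart}
\Delta\big(v_n(t);\vp,x^n(t)\big)\le\eta_n,\qquad\big|\mu_j\dot x_j^n+\langle g,(B\vp_j')^{[j]}\rangle\big|\le\eta_nK .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: $P\to Q:=\sum_jq_j$ uniformly on $I_n$.} Otherwise, by continuity, along a subsequence $P$ would take at some times a fixed value outside $\mathcal Q$. This contradicts Lemmas~\ref{L:comp} and~\ref{L:prop}. In particular, Lemma~\ref{L:comp} applies at any sequence of times in $I_n$.

\emph{Step 2: each core keeps its profile.} Fix $j$, and take $\zeta_j\in C_c^\infty(\R;\R^m)$ so close to $B\vp_j'$ in $L^2$ that $\int\vp_j'\cdot\zeta_j\ge\mu_j/2$. For $\Psi:\R\to\R^m$ set
$$|\Psi|_*:=\sup_\xi e^{-|\xi|}|\Psi(\xi)|,\qquad\Theta(\Psi):=\int_\R(\Psi-\vp_j)\cdot\zeta_j .$$
There is $\alpha_0>0$ such that
\begin{equation}\label{transv}
|\Psi-\vp_j|_*\le2\alpha_0\quad\Longrightarrow\quad\frac d{dh}\Big|_{h=0}\Theta\big(\Psi(\cdot+h)\big)=-\int\Psi\cdot\zeta_j'\ge\frac{\mu_j}4 .
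\end{equation}
For a given profile, the translates $\psi$ with $\Theta(\psi)=0$ and $|\psi-\vp_j|_*\le\alpha_0$ are isolated, by \eqref{transv}. By \eqref{count}, the set $\mathcal D$ of all the values $|\psi-\vp_j|_*$ arising in this way is countable.

By \eqref{transv} there is $\xi_j(t_n)=\hat x_j^n/\eps+o(1)$ such that
\begin{equation}\label{orth}
\Theta\big(V(t,\xi_j(t)+\cdot)\big)=0
\end{equation}
at $t=t_n$. The implicit function theorem continues $\xi_j(t)$ as a $C^1$ solution of \eqref{orth}, in both directions of time, as long as the continuous function $\alpha(t):=|V(t,\xi_j(t)+\cdot)-\vp_j|_*$ is at most $\alpha_0$. Note that $\alpha(t_n)\to0$.

Take $\alpha_1\in(0,\alpha_0)\setminus\mathcal D$, and suppose that $\alpha(t_n')=\alpha_1$ along a subsequence. By Lemma~\ref{L:comp}, a subsequence of $V(t_n',\xi_j(t_n')+\cdot)$ converges locally uniformly to a function $\psi$ which is a profile or a constant. These functions have uniformly linear growth, so the convergence also holds for $|\cdot|_*$. Constants are excluded by \eqref{transv}. Hence $\alpha_1\in\mathcal D$, a contradiction. Since $\alpha_1$ can be arbitrarily small, $\xi_j$ is defined on all of $I_n$ and $\sup_{I_n}\alpha\to0$. We set $x_j^n:=\eps\xi_j$.

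\emph{Step 3: $\sup_{I_n}\Delta\to0$.} The gaps $\xi_{j+1}-\xi_j$ diverge uniformly on $I_n$. If not, along a subsequence one of them would take every sufficiently large fixed value $R$ at some time. Step 2 would then give $\vp_j'(\cdot+R)=\vp_{j+1}'$ for all large $R$, with indices modulo $N$. This is impossible for nonzero functions in $L^2$.

Now take any times $t_n'\in I_n$. A subsequence of $v_n(t_n')$ splits, up to lattice vectors. By Step 2 and the divergence of the gaps, its profiles include translates of $\vp_1,\dots,\vp_N$, located within $O(\eps)$ of the points $x_j^n(t_n')$. By Step 1 these exhaust the potential energy, so there are no others. Hence $\Delta(v_n(t_n');\vp,x^n(t_n'))\to0$.

\emph{Step 4: the velocity.} Differentiating \eqref{orth}, we get
$$\dot x_j^n\int V'(t,\xi_j+\cdot)\cdot\zeta_j=-\int g(t,\xi_j+\cdot)\cdot\zeta_j .$$
The integral on the left tends uniformly to $\int\vp_j'\cdot\zeta_j$. Therefore
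$$\big|\mu_j\dot x_j^n+\langle g,(B\vp_j')^{[j]}\rangle\big|\le\big(C\|\zeta_j-B\vp_j'\|_{L^2}+o(1)\big)K .$$
We conclude by letting $\zeta_j\to B\vp_j'$ slowly enough as $n\to\infty$.
\end{proof}

\begin{corollary}\label{C:track}
Assume \eqref{count}. Given $\vp_1,\dots,\vp_N$ and $\eta>0$, there is $\delta>0$ with the following property. If in Lemma~\ref{L:track} we replace $\sup_{I_n}\eps K\to0$ by $\sup_{I_n}\eps K\le\delta$, then the conclusion holds for large $n$ with $\eta_n=\eta$.
\end{corollary}

\begin{proof}
Otherwise there is a counterexample for each $\delta=1/k$. Choosing from each of them one term for which the conclusion fails, with sufficiently large index, we obtain a sequence that contradicts Lemma~\ref{L:track}.
\end{proof}

We note two consequences of \eqref{chart} and \eqref{g}. First, $|\dot x_j^n|\le CK$. Second, for $X\in C^\infty(\T)$,
\begin{equation}\label{drag}
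\Big|\sum_j\mu_j\dot x_j^nX(x_j^n)+\int_\T\eps Bv_t\cdot v_x\,X\Big|\le\big(C\eta_n\|X\|_{L^\infty}+o(1)\big)K
\end{equation}
uniformly on $I_n$. Indeed, $\vp_j'(\xi)\big(X(x+\eps\xi)-X(x)\big)\to0$ in $L^2(d\xi)$, uniformly in $x$. The constants depend on the chain but not on $\eta_n\le1$.

\section{Proof of Theorem~\ref{TH2}}\label{S:2}

By Theorem~\ref{TH1}(ii), $K$ is bounded in $L^2_{\rm loc}((0,+\infty)\setminus\mathcal T)$. By \eqref{H1} and \eqref{tail}, the measures $\eps Bv_x\cdot v_x\,dx\,dt$ are locally bounded for these times. We pass to a subsequence such that, away from $\mathcal T$,
$$K\rightharpoonup K_0\ \text{ in }L^2_{\rm loc},\qquad K^2dt\rightharpoonup\nu,\qquad\eps Bv_x\cdot v_x\,dx\,dt\rightharpoonup\mathfrak m .$$
These limits are not affected by the further subsequences taken below. We call $t_0\notin\mathcal T$ \emph{regular} if it is not an atom of $\nu$. All but countably many times are regular.

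\emph{Step 1: local trajectories.} Let $t_0$ be regular. Integrating $(\eps^2D)'\le CK^2$ and averaging over the initial time, we get for small $\tau$
$$\limsup_{n\to\infty}\ \sup_{|t-t_0|\le\tau}\eps^2K^2\le C\,\nu([t_0-2\tau,t_0+2\tau]).$$
The right-hand side tends to $0$ with $\tau$. Choose good times $t_n\to t_0$ and a subsequence along which $v_n(t_n)$ splits into $\vp_1,\dots,\vp_N$, at convergent points.

For each $\eta\in(0,1]$, Corollary~\ref{C:track} gives curves $x_j^n$ on an interval $I=I(t_0,\eta)$ centered at $t_0$. They are bounded in $H^1(I)$, so a subsequence converges, uniformly and weakly in $H^1$, to curves $x_j$. By \eqref{step}, $\partial_xv_0=\sum_jb(\vp_j)\delta_{x_j(t)}$ on $I$. This proves (i), with $\mathcal R$ the complement of the union of the interiors of these intervals.

\emph{Step 2: the law of motion.} By \eqref{chart}, $BV'\cdot V'$ is within $C\eta$ of $\sum_j(B\vp_j'\cdot\vp_j')^{[j]}$ in $L^1$, and $C_j$ contains the interval of radius $1/(2\eta)$ about $\xi_j$. Hence $\mathfrak m=\mathfrak m_t\,dt$ outside $\mathcal R$, and in total variation
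\begin{equation}\label{mass}
\Big\|\mathfrak m_t-\sum_j\mu_j\delta_{x_j(t)}\Big\|\le\omega(\eta)\quad\text{for a.e. }t\in I .
\end{equation}
Here $\omega$ depends on the chain, and $\omega(\eta)\to0$ as $\eta\to0$. Next we pass to the weak limit in \eqref{drag}, using Theorem~\ref{TH1}(iii), for a countable dense set of functions $X$. After enlarging $\omega$, we obtain
\begin{equation}\label{approx}
\Big|\sum_{j:\,x_j(t)=x}\mu_j\dot x_j(t)-\mathcal F(t,x)\Big|\le\omega(\eta)K_0(t)
\end{equation}
for a.e.\ $t\in I$ and every dislocation $x\in\T$ of $v_0(t)$.

For each integer $k$, the regular times are covered by countably many intervals $I(t_0,\eta)$ with $\omega(\eta)\le1/k$. Two $H^1$ curves have the same derivative a.e.\ on the set where they meet. So, for a.e.\ $t$, all the curves of these countable families through a dislocation $x$ have the same velocity $\dot x$. By \eqref{mass} and \eqref{approx}, $|\mathfrak m_t(\{x\})\dot x-\mathcal F(t,x)|\le(K_0(t)+|\dot x|)/k$ for all $k$. Thus
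\begin{equation}\label{exact}
\mathfrak m_t(\{x\})\,\dot x=\mathcal F(t,x).
\end{equation}

\emph{Step 3: the drag.} Almost every $t_0$ is regular, satisfies \eqref{fatou}, and is a Lebesgue point of $t\mapsto\int X\,d\mathfrak m_t$ for a countable dense set of functions $X$. For such a time we carry out Step 1 with $t_n=t_0$, along a subsequence on which $K(t_0)$ is bounded. The chain and the points $x_j(t_0)$ are the same for every $\eta$. Hence \eqref{mass} gives $\mathfrak m_{t_0}=\sum_j\mu_j\delta_{x_j(t_0)}$. By Step 3 of Section~\ref{S:1}, the profiles located at a given dislocation form a chain between its two values, and they satisfy \eqref{group}. Together with \eqref{exact}, this proves (ii).

\emph{Step 4: nondegenerate cores.} If the $\vp_j$ are nondegenerate, we use in Step 1 and in the definition of $\mathcal R$ only values of $\eta$ small enough for the following argument. Consider a subinterval of $I$ on which the points $x_j(t)$ are distinct. Fix $t$ in it, and a subsequence along which $K(t)$ is bounded and $v_n(t)$ splits.

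Since $\Delta\le\eta$, the set $S'$ stays at bounded distance from the points $\xi_j(t)$. So the profiles of this splitting are the limits $\psi_j$ of $V(t,\xi_j(t)+\cdot)$. The gaps diverge, and thus $\|\psi_j-\vp_j\|_{H^1(\R)}\le\eta$. By Lemma~\ref{L:isol}, $\psi_j$ is a translate of $\vp_j$. Hence $\eps Bv_x\cdot v_x\,dx\rightharpoonup\sum_j\mu_j\delta_{x_j(t)}$.

These measures are uniformly bounded on $I$, and $|\{K>R\}|$ is small by \eqref{tail}. As in Step 5 of Section~\ref{S:1}, it follows that $\mathfrak m_t=\sum_j\mu_j\delta_{x_j(t)}$ a.e.\ on the subinterval. Now \eqref{exact} is \eqref{ODE}, whose right-hand side is smooth. This proves (iii). \qed

\section{Proof of Theorem~\ref{TH4}}\label{S:4}

Let $\eps_n\to0$. The data \eqref{glued} split into $\vp_1,\dots,\vp_N$. By Lemma~\ref{L:prop}, they satisfy \eqref{data} and $\eps K(0)\to0$. We pass to a subsequence as in Theorem~\ref{TH1}. It suffices to identify its limit on $[0,T]$.

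Choose $\gamma_n\to0$ with $\gamma_n>\eps^2D(0)$ and $\gamma_n/\eps^2\to+\infty$. Let $T_n$ be the first time at which $\eps^2D=\gamma_n$, or $T_n:=T$ if there is no such time in $[0,T]$. Lemma~\ref{L:track} gives curves $x_j^n$ on $[0,T_n]$. Let $d>0$ be the smallest gap of the solution of \eqref{ODE} on $[0,T]$. Let $\tau_n$ be the first time at which a gap between the $x_j^n$ equals $d/2$, or $\tau_n:=T_n$ if there is none. We claim that
\begin{equation}\label{noreact}
\eps^2D(\tau_n)<\gamma_n\quad\text{for large }n .
\end{equation}

Suppose not. Along a subsequence, at time $\tau_n$ we then have $D\to+\infty$ and $D'\ge0$. Let $\hat g:=g/\|g\|$ at that time. By \eqref{Dprime},
\begin{equation}\label{quad}
[\hat g]^2+\langle D^2W(V)\hat g,\hat g\rangle\le o(1).
\end{equation}
So $\hat g$ is bounded in $H^{1/2}$, and we may assume that $\hat g(\xi_j+\cdot)\to\psi_j\in H^{1/2}(\R)$ in $L^2_{\rm loc}$. The matrix $D^2W(V)-c_1$ is nonnegative outside a bounded neighborhood of the points $\xi_j$. By lower semicontinuity, \eqref{quad} gives
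$$\sum_j\Big([\psi_j]^2+\int_\R D^2W(\vp_j)\psi_j\cdot\psi_j\Big)+c_1\Big(1-\sum_j\|\psi_j\|_{L^2}^2\Big)\le0 .$$
Each bracket is nonnegative. By stability, each $\psi_j$ is a multiple of $\vp_j'$, and $\sum_j\|\psi_j\|_{L^2}^2=1$.

On the other hand, we may assume that the points $x_j^n(\tau_n)$ converge, and their limits are distinct. Take $X$ equal to $1$ near the $j$-th limit and to $0$ near the others. The right-hand side of \eqref{stress} is bounded, by \eqref{BV}. Dividing by $\|g\|\to+\infty$ and using \eqref{g}, we get $\int\psi_j\cdot B\vp_j'=0$. Hence all the $\psi_j$ vanish. This contradiction proves \eqref{noreact}.

The derivatives $\dot x_j^n$ are equi-integrable, by \eqref{tail}. We extend the curves by constants after $\tau_n$. Along a subsequence $\tau_n\to\tau$, the curves converge uniformly, and their derivatives converge weakly in $L^1$. By \eqref{step}, the limit curves are the dislocations of $v_0$ on $[0,\tau]$. By \eqref{drag} and Theorem~\ref{TH1}(iii), they solve \eqref{ODE} with initial values $x_j^0$. By uniqueness, their gaps are at least $d$. Thus $\tau_n=T_n$ for large $n$, and \eqref{noreact} gives $T_n=T$. \qed

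\section{Proof of Theorem~\ref{TH3}}\label{S:3}

For each integer $i$, choose a countable $C^1$-dense set among the smooth periodic functions that vanish on the $1/i$-neighborhood of $Z$. Enumerate all these functions, and multiply them by positive constants so that
$$\|Y_k\|_{C^k}\le2^{-k},\qquad|Y_k|\le2^{-k-1}W .$$
Then $W/2\le W_\theta\le3W/2$, and the first assertions of the theorem follow. By Lemma~\ref{L:isol}, it remains to prove nondegeneracy.

There are countably many pairs of wells, so we may fix $a^-\ne a^+$ in $Z$. Let $\gamma$ be a smooth function equal to $a^\pm$ near $\pm\infty$. The profiles from $a^-$ to $a^+$ are the zeros in $\gamma+H^1(\R)$ of the smooth map
$$\Phi(\theta,\vp):=\Lambda\vp+\nabla W_\theta(\vp)\in L^2(\R).$$

We use two standard facts. The first is the parametric form of the Sard--Smale theorem \cite{Sma}. Let $\Xi(\theta,u)$ be a smooth map from an open subset of a product of separable Hilbert spaces to a Hilbert space. Suppose that, at every zero, $D\Xi$ is onto and $D_u\Xi$ is Fredholm. Then, for $\theta$ outside a meagre set, $D_u\Xi$ is onto at every zero of $\Xi(\theta,\cdot)$.

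The second is unique continuation:
\begin{equation}\label{UC}
\text{if $u'\in L^2(\R)$ and $u'=\Lambda u=0$ on an interval, then $u$ is constant.}
\end{equation}
Indeed, $u'+iHu'$ belongs to the Hardy space of the half-plane and vanishes on an interval.

As in Floer theory \cite{FHS}, transversality requires a point that the solution visits only once. Let $\hat\vp$ be the projection of a profile $\vp$ to $\R^m/\mathcal L$. The \emph{fiber} of $x$ is the set $\hat\vp^{-1}(\hat\vp(x))$. We call $x$ \emph{ordinary} if $\vp(x)\notin Z$ and $\vp'\ne0$ on its fiber. The fiber is then finite. We call $x$ \emph{simple} if it is ordinary and its fiber is $\{x\}$.

An \emph{overlap} consists of an interval $I$ of ordinary points on which $\hat\vp$ is injective, a smooth map $h:I\to\R\setminus I$, and a vector $\lambda\in\mathcal L$, such that
$$\vp(h(x))=\vp(x)+\lambda\quad\text{and}\quad|\vp'(h(x))|\ne|\vp'(x)|\qquad\text{for }x\in I .$$

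\begin{lemma}\label{L:alt}
Every profile has a simple point or an overlap.
\end{lemma}

\begin{proof}
The critical values of $\hat\vp$ have zero length, while its image has positive length. So there are ordinary points. Let $x_0$ be one whose fiber has minimal cardinality, and suppose that it is not simple.

Take disjoint intervals about the points of its fiber on which $\hat\vp$ is an embedding. Since $\vp(\pm\infty)\in Z$, the fiber of each $x$ near $x_0$ lies in their union. Thus $x$ is ordinary and, by minimality, its fiber meets each of these intervals. This gives $I$, $h$ and $\lambda$ with $\vp\circ h=\vp+\lambda$ on $I$. If $|h'|\ne1$ somewhere, we obtain an overlap by shrinking $I$.

Otherwise $h(x)=\pm x+c$. By \eqref{prof} and the periodicity of the potential, \eqref{UC} applies to $\vp(\pm\,\cdot+c)-\vp$. So this function equals $\lambda$ on $\R$. With the sign $+$, we have $c\ne0$ and $\vp'\in L^2$ is periodic, which is impossible. With the sign $-$, the limits at $\pm\infty$ give $\lambda=a^+-a^-=a^--a^+$, which is also impossible.
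\end{proof}

\begin{lemma}\label{L:over}
For $\theta$ outside a meagre set, no profile of $W_\theta$ from $a^-$ to $a^+$ has an overlap.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to finite dimensions.} Let $\Phi(\theta_0,\vp_0)=0$. Let $\mathcal N$ be the kernel of the linearized operator, and $d$ its dimension. The elements of $\mathcal N$ lie in every $H^k$. By the implicit function theorem, the solutions of $\Phi(\theta,\vp)\in\mathcal N$ near $(\theta_0,\vp_0)$ form a smooth family $\vp_{\theta,z}$, where $z\in\mathcal N$ is the $L^2$ projection of $\vp-\vp_0$. Iterating the equation shows that $\vp_{\theta,z}(x)$ is smooth in $(\theta,z,x)$. Countably many such families contain all the zeros of $\Phi$. We may therefore fix one of them, and fix $\lambda\in\mathcal L$.

Let $r:=d+1$, and for $x,x'\in\R^r$ define
$$\Xi(\theta,z,x,x'):=\big(\vp_{\theta,z}(x_l')-\vp_{\theta,z}(x_l)-\lambda\big)_{l=1,\dots,r}\in\R^{mr}.$$
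Let $\Omega$ be the open set on which $D\Xi$ is onto. For $\theta$ outside a meagre set, the zeros of $\Xi(\theta,\cdot)$ in $\Omega$ form a possibly empty manifold of dimension $d+2r-mr\le d$. Here we use $m\ge2$.

Suppose that $\vp=\vp_{\theta,z}$ is a profile with an overlap $(I,h,\lambda)$. The points $(z,x,x')$ with distinct $x_l\in I$ and $x_l'=h(x_l)$ form a manifold of zeros of dimension $r>d$. So it suffices to show that these points lie in $\Omega$.

\emph{Step 2: surjectivity.} At such a point, let $(n_1,\dots,n_r)$ be orthogonal to the range of $D\Xi$. Varying $x_l$ and $x_l'$ gives
\begin{equation}\label{normal}
n_l\cdot\vp'(x_l)=n_l\cdot\vp'(x_l')=0 .
\end{equation}
Let $L:=\Lambda+D^2W_\theta(\vp)$. Let $\mathcal K:L^2\to H^1\cap\mathcal N^\perp$ be the bounded operator defined by $L\mathcal Ku-u\in\mathcal N$. The derivative of $\vp_{\theta,z}$ with respect to $\theta_k$ is $-\mathcal K\nabla Y_k(\vp)$. Set
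$$\varpi:=\sum_ln_l\,(\delta_{x_l'}-\delta_{x_l})\in H^{-1},\qquad\Psi:=\mathcal K^*\varpi\in L^2 .$$
Varying $\theta$ and using the density of the $Y_k$, we get
\begin{equation}\label{annih}
\int_\R\nabla Y(\vp)\cdot\Psi=0\quad\text{for all smooth periodic $Y$ that vanish near $Z$.}
\end{equation}
Since $\mathcal KLu=u$ for $u\in H^1\cap\mathcal N^\perp$, we have $L\Psi-\varpi\in\mathcal N$. Hence $(\Lambda+1)\Psi-\varpi\in L^2$. The fundamental solution of $\Lambda+1$ is $\frac1\pi\log^+\frac1{|x|}+O(1)$, and $(\Lambda+1)^{-1}L^2\subset L^\infty$. Therefore
$$\Psi(x)=\frac1\pi\sum_ln_l\Big(\log^+\frac1{|x-x_l'|}-\log^+\frac1{|x-x_l|}\Big)+O(1).$$

Fix $l$ and let $p_0:=\vp(x_l)$. Let $\chi\ge0$ be an even cutoff equal to $1$ near $0$. For small $\varrho$, we take for $Y$ the periodic extension of
$$p\mapsto n_l\cdot(p-p_0)\,\chi\big(|p-p_0|/\varrho\big).$$
The function $\nabla Y(\vp)$ is uniformly bounded, and is supported within $O(\varrho)$ of the fiber of $x_l$. The only singularities of $\Psi$ in this fiber are $x_l$ and $x_l'$. Near $x_l$, \eqref{normal} gives
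$$n_l\cdot\nabla Y(\vp(x))=|n_l|^2\chi\big(|\vp(x)-p_0|/\varrho\big)+O(\varrho^2),$$
and the same holds near $x_l'$ with $p_0+\lambda$ in place of $p_0$. So \eqref{annih} becomes
$$0=\varrho\log\frac1\varrho\,\bigg[\frac{|n_l|^2}\pi\Big(\frac1{|\vp'(x_l')|}-\frac1{|\vp'(x_l)|}\Big)\int_\R\chi+o(1)\bigg].$$
The two speeds are different, so $n_l=0$. Thus $D\Xi$ is onto.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{TH3}]
Let $\tilde\Phi(\theta,\vp,c):=\Phi(\theta,\vp)+c\vp'$, with $c\in\R$. Let $\tilde\Omega$ be the open set on which $D\tilde\Phi$ is onto and $D_{(\vp,c)}\tilde\Phi$ is Fredholm. We claim that $(\theta,\vp,0)\in\tilde\Omega$ whenever $\vp$ is a profile with a simple point $x_0$.

By Lemma~\ref{L:isol}, the Fredholm property holds and the range of $D\tilde\Phi$ is closed. Let $\Psi$ be orthogonal to this range. Then $L_\vp\Psi=0$, so $\Psi$ is smooth. Moreover $\int\Psi\cdot\vp'=0$, and \eqref{annih} holds.

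A small ball about $\hat\vp(x_0)$ is visited by $\hat\vp$ only near $x_0$. Choose coordinates $(p_1,p^\perp)$ on it in which $\vp(x)=(x,0)$, and let $(\Psi_1,\Psi^\perp)$ be the components of $\Psi$ in these coordinates. In \eqref{annih}, take $Y=k(p_1)\cdot p^\perp$ and then $Y=k(p_1)$, cut off in $p^\perp$, with arbitrary vector and scalar test functions $k$. We find that, near $x_0$, $\Psi^\perp=0$ and $\Psi_1$ is a constant $\alpha$.

Thus $\Psi-\alpha\vp'\in\ker L_\vp$ vanishes on an interval. By \eqref{UC} it vanishes identically. Since $\int\Psi\cdot\vp'=0$, we get $\Psi=0$, which proves the claim.

We now apply the Sard--Smale theorem on $\tilde\Omega$, together with Lemmas~\ref{L:alt} and~\ref{L:over}. For $\theta$ outside a meagre set, every profile $\vp$ has a simple point and satisfies
$$\operatorname{Ran}L_\vp+\R\vp'=L^2(\R).$$
Hence $\ker L_\vp$ has dimension one, and $\vp$ is nondegenerate.
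\end{proof}

\end{document}
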